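\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Om}{\Omega}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\oo}{\mathrm{o}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\erf}{erf}

\begin{document}

\title[Well-Posedness and Pinch-Off in Hele-Shaw Cells]{Well-Posedness and Pinch-Off in Rotating Hele-Shaw Cells with Coriolis Effects}
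\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two-phase flow with surface tension in a rotating Hele-Shaw cell with Coriolis effects is shown to be well-posed for every initial Jordan curve of the critical class $C^1$, and the stability of the circle is decided for all densities. The solutions need not be global: for all values of the parameters there is a smooth drop that pinches off in finite time. The same is proved for the classical one-phase problem.
\end{abstract}

\maketitle

\section{Introduction}

When a Hele-Shaw cell containing two immiscible fluids is rotated, their interface moves under capillary, centrifugal, and Coriolis forces. Averaging across the gap leads to the modified Darcy law
$$
\nabla P_j=-\alpha_jv_j+\beta_jv_j^\perp
$$
for the inner and the outer fluid ($j=\ii,\oo$), see \cite{AGM}. Escher, Guidotti, and Walker \cite{EGW} proved that the resulting free boundary problem has a unique local solution if the initial interface is close to the unit circle in a little H\"older space $h^{4+\theta}$. They also showed that the circle is stable if the outer fluid is the denser one and unstable if it is the lighter one. Two questions remain: which interfaces can be evolved, and can they be evolved forever?

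The second question is an old one even for a cell at rest. Constantin et al.\ \cite{CDGKSZ} asked whether a neck of viscous fluid can break in finite time and proposed the lubrication model $h_t+(hh_{xxx})_x=0$ for its half-width. Computations and formal expansions indicate that it can, see \cite{ABB} for the model, \cite{Alm} for the free boundary problem, and \cite{ACE} for rotating cells. For the model with a pressure imposed at the ends, Constantin, Elgindi, Nguyen, and Vicol \cite{CENV} proved pinch-off in finite \emph{or infinite} time. The recent preprint \cite{TF} concerns finite-time rupture for the mobilities $h^n$ with $0<n<1$, whereas a Hele-Shaw neck has $n=1$. We know of no earlier proof of pinch-off for the free boundary problem with surface tension.

This paper addresses both questions. Every $C^1$ Jordan curve is shown to generate a unique solution, which is smooth for positive times. No smallness or star-shapedness is required, and $C^1$ is critical for the scaling of the principal part. The stability result is extended to $C^1$ perturbations and to equal densities. We then prove that global existence fails: whatever the viscosities, densities, and Coriolis coefficients, some smooth dumbbell pinches off in finite time. This includes the classical two-phase and one-phase problems without rotation.

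Well-posedness rests on the fact that the Cauchy integral, as an operator on a H\"older space, depends analytically on the curve in the $C^1$ norm. For the pinch-off we derive an energy estimate in which the half-width $\delta(t)$ of the neck enters only through $\dot\delta^4\delta^{-3/2}$. The energy gives some regularity of $\dot\delta$ in time, and a regular \emph{positive} function has a small derivative where it is small, as in Glaeser's inequality \cite{Gl}. The estimate therefore closes as long as the neck does not break, however thin it becomes. A shooting argument based on an explicit limit problem then forces it to break.

Without Coriolis effects there are many results on the local theory, for instance \cite{ES} in H\"older spaces and \cite{Ng} for graphs in all subcritical Sobolev spaces. Matioc and Walker \cite{MW} use layer potentials to treat star-shaped one-phase drops in $H^r$, $r>3/2$. Chen, Hu, and Nguyen consider critical data for graphs when the viscosities are equal \cite{CHN1}. With a viscosity jump they require a logarithmic modulus of continuity of the slope \cite{CHN2}, a condition that is not needed here. Our time-weighted norms are of the kind used in these two papers. For the stability of circular drops see also \cite{CP,YT,GGPS}, and for rigorous lubrication limits in other regimes see \cite{GO,MP}.

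\section{Governing Equations and Main Results}

We recall the model, rewrite it for a stream function, and state the theorems.

\subsection{Governing Equations}

We identify $\R^2$ with $\C$ and write $z=x+iy$ and $v^\perp=iv$. The cell is $\Om=\{|z|<R\}$ with $R\ge2$. A Jordan curve $\Gamma(t)\subset\Om$ separates the inner region $\Om^\ii(t)$ from the outer region $\Om^\oo(t)$. It is oriented counterclockwise, with arclength $s$, unit tangent $\tau$, normal $\nu=-i\tau$, curvature $\kappa$ (positive on circles), and normal velocity $V$. The equations of \cite{EGW} are
\begin{align}
\nabla P_j=-\alpha_jv_j+\beta_jv_j^\perp,\quad \operatorname{div}v_j&=0&&\text{in }\Om^j(t),\ j=\ii,\oo,\label{e1}\\
P_\ii-P_\oo=K&:=\sigma\kappa+\gamma|z|^2&&\text{on }\Gamma(t),\label{e2}\\
V=v_\ii\cdot\nu&=v_\oo\cdot\nu&&\text{on }\Gamma(t),\label{e3}\\
v_\oo\cdot z&=0&&\text{on }\partial\Om.\label{e4}
\end{align}
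Here $\sigma,\alpha_\ii,\alpha_\oo>0$, the Coriolis coefficients $\beta_j$ are real, and $\gamma=(\varrho_\oo-\varrho_\ii)\omega^2/2$ is determined by the densities $\varrho_j$ and the angular velocity $\omega$. We put
$$
A:=\alpha_\ii+\alpha_\oo,\qquad B:=\beta_\oo-\beta_\ii .
$$
All results also cover the classical \emph{one-phase problem} $\alpha_\oo=\beta_\oo=\beta_\ii=0$, in which $P_\oo=0$ and $v_\oo$ is dropped.

\subsection{The System in Terms of a Stream Function}

The velocity can be written as $-\nabla^\perp\psi=(\psi_y,-\psi_x)$ with $\psi\in H^1_0(\Om)$. Darcy's law states that $F_j:=\psi+i(P_j-\beta_j\psi)/\alpha_j$ is holomorphic in $\Om^j$. The other equations become
\begin{equation}\label{RH}
\begin{gathered}
\re F_\ii=\re F_\oo=\psi,\quad \alpha_\ii\im F_\ii-\alpha_\oo\im F_\oo-B\psi=K\quad\text{on }\Gamma,\\
\re F_\oo=0\quad\text{on }\partial\Om,
\end{gathered}
\end{equation}
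together with $V=\psi_s$. In the one-phase problem $F_\oo$ only serves to normalize and extend $\psi$. Differentiating \eqref{RH} along a smooth interface gives
\begin{equation}\label{jump}
\alpha_\ii\partial_\nu\psi_\ii-\alpha_\oo\partial_\nu\psi_\oo=K_s+BV,
\end{equation}
where $\psi_j=\psi|_{\Om^j}$. Hence, with $\alpha:=\alpha_j$ in $\Om^j$,
\begin{equation}\label{weak}
\int_\Om\alpha\nabla\psi\cdot\nabla\phi+\int_\Gamma(K+B\psi)\,\rd\phi=0,\qquad\phi\in H^1_0(\Om).
\end{equation}

\subsection{Main Theorems}

Let $\cJ$ be the set of regular $C^1$ Jordan curves in $\Om$, with the topology of $C^1$ convergence of parametrizations. A \emph{solution} on $[0,T)$ is a continuous map $\Gamma:[0,T)\to\cJ$ with the following properties for $t>0$. Locally in time it has regular parametrizations that are continuous with values in $C^3$ and continuously differentiable with values in $C^1$, and \eqref{e1}--\eqref{e4} hold with $P_j(t)\in C^1(\overline{\Om^j(t)})$. The classical solutions of \cite{EGW} belong to this class.

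\begin{thm}\label{T1}
For every $\Gamma^0\in\cJ$ there is a unique maximal solution with $\Gamma(0)=\Gamma^0$, defined on an interval $[0,T^+)$. It is smooth for $t>0$, and the solutions form a continuous local semiflow on $\cJ$. If $T^+<\infty$, then $\Gamma(t)$ has no accumulation point in $\cJ$ as $t\to T^+$.
\end{thm}

The pressures are determined up to a common function of time.

\begin{thm}\label{T2}
Among the curves in $\cJ$ enclosing the area $\pi$, the unit circle is stable if and only if $\gamma\ge0$. In that case solutions starting near it are global and converge exponentially, in every $C^k$, to a circle of radius one. If $\gamma>0$, this circle is centered at the origin.
\end{thm}

By a \emph{pinched dumbbell} we mean a smooth regular closed curve $\Gamma_*\subset\Om$ that is symmetric about both axes and has the origin as its only multiple point. Near the origin it is required to run along the two parabolas $y=\pm x^2$, with the enclosed region $\{|y|<x^2\}$ on its left.

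\begin{thm}\label{T3}
Let $\Gamma_*$ be a pinched dumbbell and $\ve>0$. There is a $C^\infty$ Jordan curve $\Gamma^0$, $\ve$-close to $\Gamma_*$ in $C^2$, for which $T^+<\ve$. As $t\to T^+$, the interface converges in $C^2$ to a regular closed curve that touches itself at the origin and nowhere else, so that the inner fluid is cut in two. The curvature stays bounded in $C^{2/5}$, the normal velocity stays bounded in $H^1$, and the width of the neck is $O\big((T^+-t)^{5/4}\big)$.
\end{thm}

These solutions arise at a threshold in a one-parameter family. We do not claim that they are stable or that the exponent $5/4$ is sharp.

\section{Proof of Theorem~\ref{T1}}\label{S3}

Let $\T=\R/L\mathbb Z$, where $L$ is the length of $\Gamma^0$, and fix $\theta\in(1/2,1)$. A prime denotes the derivative with respect to $\xi\in\T$.

\subsection{An Equivalent Problem on the Interface}

Let $\mathcal Z\subset C^1(\T,\C)$ be the open set of positively oriented embeddings into $\Om$. Let $\cT_0$ be the Fourier multiplier with symbol $i\sign k/(A-iB\sign k)$.

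\begin{lem}\label{L1}
For $z\in\mathcal Z$ and any real $K\in C^\theta(\T)$, problem \eqref{RH} on $\Gamma=z(\T)$ has a solution with $F_j\in C^\theta(\overline{\Om^j})$, and $\cT_zK:=\psi\circ z$ is uniquely determined. The map $z\mapsto\cT_z$ is real analytic from $\mathcal Z$ to $\mathcal L(C^\theta(\T))$, and $\cT_z1=0$. For $z\in\mathcal Z$ and $\eta>0$,
\begin{equation}\label{cpt}
\|(\cT_z-\cT_0)g\|_{C^\theta}\le\eta\|g\|_{C^\theta}+C(z,\eta)\|g\|_\infty .
\end{equation}
If $z$ and $K$ are smooth and depend smoothly on parameters, the same is true of $F_j$ up to the boundary.
\end{lem}

\begin{proof}
Since $\theta>1/2$, Cauchy's estimate shows that holomorphic functions in $C^\theta(\overline{\Om^j})$ belong to $H^1(\Om^j)$. If $K=0$, Stokes' formula therefore gives $\int_\Om\alpha|\nabla\psi|^2=B\int_\Gamma\psi\,\rd\psi=0$. So $\psi$ is constant in $\Om^\ii$, and $\int_{\Om^\oo}|\nabla\psi|^2=-\int_\Gamma\psi\,\rd\im F_\oo=0$ even if $\alpha_\oo=0$. Thus $\psi=0$.

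For real $\mu\in C^\theta(\T)$ put
$$
\mathcal C\mu(\zeta):=\frac1{2\pi i}\int_\T\frac{\mu\,\rd z}{z-\zeta},\qquad
F(\zeta):=i\,\mathcal C\mu(\zeta)+i\,\overline{\mathcal C\mu(R^2/\bar\zeta)} .
$$
The second term of $F$ is holomorphic in $\Om$, and $\re F=0$ on $\partial\Om$. By the Plemelj--Privalov theorem \cite[Ch.~2]{Mus}, $\mathcal C\mu$ is of class $C^\theta$ up to $\Gamma$ from either side. Its outer and inner limits are $\mathcal S_z\mu$ and $\mu+\mathcal S_z\mu$, where
$$
\mathcal S_z\mu(\xi)=\frac1{2\pi i}\int_\T\frac{\mu(\xi_1)-\mu(\xi)}{z(\xi_1)-z(\xi)}\,z'(\xi_1)\,\rd\xi_1 ,
$$
and the norm of $\mathcal S_z$ on $C^\theta$ is bounded locally uniformly in $z\in\mathcal Z$. For fixed $\mu$ and $\xi$ this integral is holomorphic in $z$. By Cauchy's estimates, $z\mapsto\mathcal S_z$ is then holomorphic in the operator norm. Problem \eqref{RH} reduces to
$$
\mathcal L_z\mu:=\alpha_\ii\mu+(\alpha_\ii-\alpha_\oo)\im F_\oo\circ z-B\re F_\oo\circ z=K,
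$$
where $\mathcal L_z$ and $\mathcal P_z\mu:=\re F_\oo\circ z$ are real analytic in $z$. Note that $\mathcal L_z1=\alpha_\ii$ and $\mathcal P_z1=0$. If $\mathcal L_z\mu=0$, the first paragraph shows that the $F_j$ are constant. Then $\mu$ is constant and hence zero.

For smooth $z$, the operator $\mathcal S_z$ differs from that of a circle by an operator with smooth kernel. For a circle, $-\mathcal S_z$ is the projection onto the negative frequencies. Up to operators with smooth kernels, $\mathcal L_z$ and $\mathcal P_z$ thus have the symbols $\frac12(A-iB\sign k)$ and $\frac i2\sign k$. As smooth embeddings are dense in $\mathcal Z$, every $\mathcal L_z$ is a compact perturbation of an isomorphism. Being injective, it is invertible, and $\cT_z=\mathcal P_z\mathcal L_z^{-1}$. For smooth $z$ we obtain \eqref{cpt} with $\eta=0$, and the general case follows by density. Finally, $(z,K)\mapsto\mu$ is smooth and commutes with translations of $\xi$, so smooth data give a smooth density $\mu$.
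\end{proof}

We next choose coordinates. Let $z_0$ parametrize $\Gamma^0$, let $n$ be a smooth vector field on $\T$ close to its normal, and let $z_1$ be smooth and sufficiently $C^1$-close to $z_0$. Then $(\xi,r)\mapsto z_1(\xi)+rn(\xi)$ is a smooth chart near $\Gamma^0$ in which $\Gamma^0$ is a $C^1$ graph. Replacing $r$ by the $r$-primitive $u$ of the modulus of the Jacobian, we get a chart $Z(\xi,u)$ with $Z_u\cdot(-iZ_\xi)=1$. Write $z[u](\xi):=Z(\xi,u(\xi))$ and $\Gamma^0=z[u_0](\T)$. The substitution $(\xi,u)\mapsto(\varphi(\xi),u/\varphi'(\xi))$ preserves the Jacobian. Given $\ve>0$, we let $\varphi$ be a smooth approximation of the change to arclength and so arrange that
\begin{equation}\label{speed}
\big\||z[u_0]'|^{-3}-1\big\|_\infty<\ve .
\end{equation}
Curves near $\Gamma^0$ in $\cJ$ correspond to functions $u$ near $u_0$ in $C^1(\T)$. Since $V|z[u]'|=u_t$, the problem becomes
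\begin{equation}\label{evol}
u_t=\partial_\xi\cT_{z[u]}K(u),\qquad K(u)=-\sigma a(\xi,u,u')u''+b(\xi,u,u'),
\end{equation}
with smooth functions $a$ and $b$, where $a=|z[u]'|^{-3}$.

\subsection{Local Well-Posedness}

Put $p:=(1+\theta)/3$ and let $T\le1$. Let $\X_T$ consist of those $u\in C([0,T],C^1)$ for which $t^p\|u(t)\|_{C^{2+\theta}}$ is bounded and tends to $0$ as $t\to0$. Let $\Y_T$ consist of those $g\in C((0,T],C^0)$ for which $t^p\|g(t)\|_{C^\theta}$ has these two properties. The norms are
$$
\|u\|_{\X_T}=\sup_t\big(\|u(t)\|_{C^1}+t^p\|u(t)\|_{C^{2+\theta}}\big),\qquad
\|g\|_{\Y_T}=\sup_tt^p\|g(t)\|_{C^\theta}.
$$
The operator $\mathcal A:=-\sigma\cT_0\partial_\xi^3$ has the symbol $-\sigma|k|^3/(A-iB\sign k)$.

\begin{lem}\label{L2}
For $u_0\in C^1$ and $g\in\Y_T$, the solution of $u_t=\mathcal Au+g'$, $u(0)=u_0$, belongs to $\X_T$. It satisfies $\|u\|_{\X_T}\le C_0(\|u_0\|_{C^1}+\|g\|_{\Y_T})$ with $C_0$ independent of $T$.
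\end{lem}

\begin{proof}
The operators $e^{t\mathcal A}$ are convolutions with dilates of an integrable kernel of mass one, so they form a bounded, strongly continuous semigroup on $C^1$. On the Littlewood--Paley blocks of nonzero frequency we have $\|\Delta_je^{t\mathcal A}f\|_\infty\le Ce^{-c8^jt}\|\Delta_jf\|_\infty$. This gives the bound for $e^{t\mathcal A}u_0$, and the condition at $t=0$ follows by approximating $u_0$ with smooth functions. If $\|g\|_{\Y_T}\le1$, the Duhamel integral $v$ satisfies
$$
\|\Delta_jv(t)\|_\infty\le C2^{j(1-\theta)}\int_0^te^{-c8^j(t-t')}(t')^{-p}\,\rd t'\le C2^{j(1-\theta)}t^{-p}\min\{t,8^{-j}\}.
$$
Hence $\sup_j2^{j(2+\theta)}\|\Delta_jv\|_\infty\le Ct^{-p}$ and $\sum_j2^j\|\Delta_jv\|_\infty\le C$. The behavior at $t=0$ follows by applying this bound on shorter intervals.
\end{proof}

Equation \eqref{evol} reads $u_t=\mathcal Au+\cG(u)'$ with $\cG(u):=\cT_{z[u]}K(u)+\sigma\cT_0u''$. Let $\mathbb B_r$ be the closed ball of radius $r$ in $\X_T$ about $\bar u:=e^{t\mathcal A}u_0$.

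\begin{lem}\label{L3}
For small $r$ and $T$ the map $\cG:\mathbb B_r\to\Y_T$ is smooth, and $\|D\cG\|\le C_1\ve+o(1)$ on $\mathbb B_r$ as $r+T\to0$. The constant $C_1$ does not depend on the chart.
\end{lem}

\begin{proof}
The norms $|f|_t:=\|f\|_\infty+t^{\theta/3}[f]_{C^\theta}$ are submultiplicative. Superposition with a smooth function is smooth with respect to them, uniformly in $t$. By interpolation,
$$
|u|_t+|u'|_t+t^{1/3}|u''|_t\le C\|u\|_{\X_T},
$$
while $t^p\|g\|_{C^\theta}\le t^{1/3}|g|_t$. Together with Lemma~\ref{L1} this shows that $\cG$ is smooth. On $\mathbb B_r$ we have $\|u-u_0\|_{C^1}+t^p\|u\|_{C^{2+\theta}}=o(1)$, whence $t^{\theta/3}\|u\|_{C^{1+\theta}}+t^{1/3}|u''|_t=o(1)$ by interpolation. Using \eqref{speed} we find $|a-1|_t\le\ve+o(1)$ and
$$
t^{1/3}|K(u)|_t=o(1),\qquad t^{1/3}|DK(u)v+\sigma v''|_t\le(C\ve+o(1))\|v\|_{\X_T}.
$$
Now write
$$
D\cG(u)v=D\cT_{z[u]}[Z_uv]K(u)+(\cT_{z[u]}-\cT_0)DK(u)v+\cT_0\big(DK(u)v+\sigma v''\big).
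$$
The first and third terms are covered by these estimates. The second is $o(1)\|v\|_{\X_T}$ by \eqref{cpt} at $z[u_0]$, the continuity of $\cT_z$, and $t^p\|g\|_\infty\le T^{\theta/3}t^{1/3}|g|_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Choose the chart with $\ve=1/(4C_0C_1)$, then $r$ small, and then $T$ small. Since $\|\cG(\bar u)\|_{\Y_T}\to0$ as $T\to0$, Duhamel's formula defines a contraction of $\mathbb B_r$ for all initial values in a $C^1$ neighborhood of $u_0$. The fixed point depends smoothly on the initial value, and we may assume that it satisfies \eqref{speed} at all times. Any solution in $\X_T$ lies in the corresponding ball after $T$ is reduced. Repeating this observation at later times proves uniqueness in $\X_T$.

For regularity we use Angenent's parameter trick \cite{Ang}. For $\lambda$ near $(0,0,1)$, the function $u(\xi+\lambda_1+\lambda_2t,\lambda_3t)$ solves \eqref{evol} with the chart $Z(\xi+\lambda_1+\lambda_2t,\cdot)$, with the right side multiplied by $\lambda_3$, and with $\lambda_2\partial_\xi u$ added. This is a smooth perturbation of the contraction, so its fixed point is smooth in $\lambda$ and in the initial value. Varying $\lambda_2$ and $\lambda_3$ shows that $u$ is smooth for $t>0$ and that $u_0\mapsto u(t)$ is smooth from $C^1$ to every $C^k$. Varying $\lambda_1$ shows that
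\begin{equation}\label{cont}
\text{$u\in C([0,T],C^\infty)$ depends continuously on $u_0\in C^\infty$.}
\end{equation}
By Lemma~\ref{L1} we have obtained a solution of \eqref{e1}--\eqref{e4}.

If $\tilde u$ is any solution with initial value $u_0$, then $\tilde u(t_0+\cdot)\in\X_T$ for small $t_0,T>0$. It is therefore the solution constructed from $\tilde u(t_0)$, and letting $t_0\to0$ gives $\tilde u=u$. The remaining assertions follow by continuation, because the existence time is locally uniform on $\cJ$.
\end{proof}

\section{Proof of Theorem~\ref{T2}}

In the chart $Z=\sqrt{1+2u}\,e^{i\xi}$, the curves enclosing the area $\pi$ correspond to the space $E$ of functions in $C^1(\T)$ with mean zero. By Section~\ref{S3}, the time-$T$ map $\Phi$ is smooth near $0\in E$ for some $T>0$. Since $K(0)$ is constant and $\cT_z1=0$, the linearization of \eqref{evol} is $u_t=\partial_\xi\cT_{z[0]}(-\sigma u''-\sigma u+2\gamma u)$. Separating variables in \eqref{jump} gives the eigenvalues found in \cite{EGW},
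$$
q_n=-\frac{|n|\big(\sigma(n^2-1)+2\gamma\big)}{A_n-iB\sign n},\qquad A_n=\alpha_\ii+\alpha_\oo\frac{R^{2|n|}+1}{R^{2|n|}-1},\qquad n\ne0 .
$$
Thus $D\Phi(0)$ is compact with eigenvalues $e^{Tq_n}$. If $\gamma<0$, its spectral radius exceeds one, which implies instability \cite[Thm.~5.1.5]{Hen}.

Let $\gamma\ge0$. Put $E_0=\{0\}$ if $\gamma>0$ and $E_0=\operatorname{span}\{\cos\xi,\sin\xi\}$ if $\gamma=0$. Let $E_1$ be the closed span of the other modes. In an equivalent norm, $D\Phi(0)$ is a strict contraction of $E_1$. For $\gamma=0$ the translates of the unit circle are equilibria. They form a graph $\{c+e(c)\}$ over a neighborhood of zero in $E_0$, with $e(0)=0$ and $De(0)=0$. For $\gamma>0$ put $e=0$. In the coordinates $u=c+e(c)+v$, $v\in E_1$, every point $(c,0)$ is fixed by $\Phi$. Near zero the iterates therefore satisfy
$$
\|v_{m+1}\|\le q\|v_m\|,\qquad\|c_{m+1}-c_m\|\le C\|v_m\|
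$$
with some $q<1$. So small orbits stay small and converge geometrically to an equilibrium. The smooth dependence on the initial value, from $C^1$ to $\X_T$ and to $C^k$, completes the proof.\qed

\section{Proof of Theorem~\ref{T3}}

After rescaling pressure and time we may assume $\sigma=\alpha_\ii=1$. We write $\|\cdot\|$ for $L^2$ norms and $\|\cdot\|_r$ for the norm of $H^r(\Gamma)$. No constant in this section depends on the width of the neck.

\subsection{The Flow in a Thin Neck}

Fix $r_0\le1/40$ such that $\Gamma_*$ consists of the two parabolas in the square $|x|,|y|\le4r_0$. Call a smooth Jordan curve $\Gamma=-\Gamma$ \emph{admissible} if it is a normal graph over $\Gamma_*$ whose height $\rho$ satisfies $\|\rho\|_{C^2}\le\eta_0$. In the one-phase problem we also require symmetry about the $x$-axis. By uniqueness, the flow preserves these symmetries.

We fix $\eta_0$ so small that, for $|x|\le3r_0$, the neck lies between graphs $y=f_\pm(x)=\pm f(\pm x)$ with $|f'|\le1/4$ and $1\le f''\le3$. Its half-width $h:=(f_+-f_-)/2$ is even, and
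\begin{equation}\label{h}
\delta+\tfrac12x^2\le h(x)\le\delta+\tfrac32x^2\le r_0,\qquad\delta:=h(0).
\end{equation}
A symmetric normal graph of this size is a Jordan curve if and only if $\delta>0$. Let $N_k:=\{|x|<kr_0,\ f_-<y<f_+\}$. The curve has a collar of fixed width on its outer side, and also on its inner side away from $N_1$. Trace inequalities and boundary estimates for harmonic functions are therefore uniform in these regions. In particular,
\begin{equation}\label{trace}
\|\phi\|_0^2\le C\int_\Om\alpha|\nabla\phi|^2,\qquad\phi\in H^1_0(\Om).
\end{equation}
In the one-phase problem we shall use \eqref{trace} only when $\phi|_\Gamma$ is odd in $y$. It then follows by integrating $\phi_y$ across $N_3$ and using the Poincar\'e and trace inequalities in the two lobes.

For a function $g$ on $\Gamma$ let $g_\pm(x):=g(x,f_\pm(x))$. We extend $g$ to $Eg\in H^1_0(\Om)$ as follows. In $N_2$ we interpolate linearly in $y$. In the collars we extend constantly along the normals of $\Gamma_*$ and cut off. The two extensions are joined by a partition of unity in $N_3\setminus N_2$. Then
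\begin{equation}\label{ext}
\|\nabla Eg\|_{L^2(\Om\setminus N_2)}\le C\|g\|_1,\qquad
|\nabla Eg|\le C\Big(\frac{|g_+-g_-|}h+|g_+'|+|g_-'|\Big)\quad\text{in }N_2 .
\end{equation}
If $g(-z)=g(z)$, then $g_-(x)=g_+(-x)$, and Hardy's inequality together with \eqref{h} gives
\begin{equation}\label{hardy}
\int_{|x|<2r_0}\frac{|g_+(x)-g_+(-x)|^2}h\,\rd x\le C\|g_+'\|^2,\qquad\|\nabla Eg\|\le C\|g\|_1 .
\end{equation}
The functions $\psi$, $V=\psi_s$, and $V_s$ have this symmetry. We introduce
$$
J:=\sqrt{1+f'^2},\qquad Q:=\tfrac12(\psi_+-\psi_-),\qquad w:=-Q_x,\qquad\dot\delta:=w(0).
$$
The flux $Q$ is odd. On the upper graph $\partial_s=-J^{-1}\partial_x$, so $w$ is the even part of $JV_+$. Along a solution we have $f_t=JV_+$, hence $h_t=w$, and $\dot\delta$ is the time derivative of $\delta$.

In the next two lemmas we assume $\|V_s\|\le M$, and constants may depend on $M$. Since $V$ has mean zero, $V$ and $w$ are then bounded in $H^1$, and
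\begin{equation}\label{Q}
|Q(x)|\le|x|\big(|\dot\delta|+C|x|^{1/2}\big)\le C|x| .
\end{equation}
The first lemma shows that the lubrication law holds up to a bounded error.

\begin{lem}\label{L4}
Let $\Gamma$ be admissible with $\|V_s\|\le M$. Then $|\nabla\psi|\le C$ and $|\kappa_s|\le C$ outside $\overline{N_2}$, and
\begin{equation}\label{lub}
\Big|\nabla\psi-\frac Qh(-f',1)\Big|\le C\quad\text{in }N_2,\qquad
\Big|f'''-J^5\frac Qh\Big|\le C\quad\text{for }|x|\le2r_0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{weak} with $\phi=\psi$ and \eqref{trace} we have $\|\psi\|_0\le C$. Hence $\psi|_\Gamma$ is bounded in $H^2\subset C^{3/2}$, and $|\psi|\le C$ in $\Om$. The boundary $C^{3/2}$ estimate for harmonic functions \cite[\S8.11]{GT} gives $|\nabla\psi|\le C$ outside $N_2$.

Fix $|x_0|\le2r_0$. Put $h_0:=h(x_0)$, $m:=Q(x_0)/h_0$, and
$$
e:=\psi-\psi_+(x_0)-m\big(y-f(x_0)-f'(x_0)(x-x_0)\big).
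$$
By \eqref{h} and \eqref{Q}, $|m|(|x_0|+h_0)\le C$. The function $e$ is harmonic in $N_3$, and $e_\pm(x_0)=0$. Moreover $|f_\pm'(x)-f'(x_0)|\le C(|x_0|+|x-x_0|)$. It follows that
$$
|e|\le C|x-x_0|+C|m||x-x_0|^2\quad\text{on }\partial N_3,
$$
where on the vertical ends we use $|x-x_0|\ge r_0$. Let $z_0$ be the midpoint of the cross section $x=x_0$, and let $p(z):=(z-z_0)^2+3h_0^2$. The slope bound gives $\re p\ge\frac12(x-x_0)^2+h_0^2$ in $N_3$. Since $\re\sqrt p\ge\sqrt{\re p}$, the maximum principle yields
$$
|e|\le C\re\sqrt p+C|m|\re p\quad\text{in }N_3 .
$$
In particular $|e|\le Ch_0$ for $|x-x_0|\le h_0$. After dilation by $1/h_0$, this part of the neck has width comparable to one, and the values of $e/h_0$ on the two graphs are bounded in $C^{3/2}$. Thus $|\nabla e|\le C$ for $x=x_0$, which is the first estimate in \eqref{lub}. The other claims follow from \eqref{jump}, since on the upper graph $\nu=(-f',1)/J$ and $\kappa_s=J^{-4}f'''+O(1)$.
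\end{proof}

The second lemma is the energy estimate. Set
$$
\Theta:=\dot\delta^4\delta^{-3/2},\qquad Y:=\Big(\int_{|x|<2r_0}\Big(w_{xx}^2+\frac{Q_t^2}h\Big)\,\rd x\Big)^{1/2}.
$$

\begin{lem}\label{L5}
Along a smooth solution consisting of admissible curves with $\|V_s\|\le M$,
$$
\frac{\rd}{\rd t}\|V_s\|^2+cY^2\le C(1+\Theta)\qquad\text{with some }c>0 .
$$
\end{lem}

\begin{proof}
Let $X:=E(V\nu)$, and let a dot denote $\partial_t+X\cdot\nabla$. Then $\dot\psi\in H^1_0(\Om)$. We transport $\phi$ by the flow of $X$ and differentiate \eqref{weak} in time. With $S:=(\operatorname{div}X)I-DX-DX^{\mathsf T}$ this gives
\begin{equation}\label{dweak}
\int_\Om\alpha(\nabla\dot\psi+S\nabla\psi)\cdot\nabla\phi+\int_\Gamma(\dot K+B\dot\psi)\,\rd\phi=0,\qquad\phi\in H^1_0(\Om).
\end{equation}
The formulas $(\rd s)^{\cdot}=\kappa V\rd s$ and $\dot\kappa=-V_{ss}-\kappa^2V$ imply
\begin{gather*}
\dot K=-V_{ss}+g,\qquad g:=(2\gamma z\cdot\nu-\kappa^2)V,\qquad(\dot\psi)_s=\dot V+\kappa V^2,\\
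\frac12\frac{\rd}{\rd t}\|V_s\|^2=-\int_\Gamma\Big(V_{ss}\dot V+\frac12\kappa VV_s^2\Big)\,\rd s .
\end{gather*}

We first estimate $S\nabla\psi$ and $g$. Let
$$
\Lambda(x):=1+|V_+'(x)|+|V_+'(-x)|+\frac1{|x|}\int_{-|x|}^{|x|}|V_+'| .
$$
We have $X_-(x)=-X_+(-x)$ and $|X_+(0)|\le|\dot\delta|$. Hence both $|X_+-X_-|$ and $|Q/x|$ are at most $C(|\dot\delta|+|x|\Lambda)$. By \eqref{h}, \eqref{ext}, and \eqref{lub},
$$
|\nabla\psi|+h^{1/2}|DX|\le C\big(|\dot\delta|h^{-1/2}+\Lambda\big)\quad\text{in }N_2 .
$$
Hardy's inequality gives $\int\Lambda^2\le C$ and $\int\Lambda^4\le C(1+\|V_s\|_{L^4}^4)\le C(1+\|V_{ss}\|)$. Also $\int h^{-2}\,\rd x\le C\delta^{-3/2}$. Outside $N_2$, the gradient $\nabla\psi$ is bounded and $DX$ is bounded in $L^2$. Therefore
\begin{equation}\label{comm}
\|S\nabla\psi\|^2\le C+C\int\big(\dot\delta^4h^{-2}+\Lambda^4\big)\,\rd x\le C\big(1+\Theta+\|V_{ss}\|\big).
\end{equation}
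In the same way, Lemma~\ref{L4} gives
\begin{equation}\label{kap}
\|\kappa_s\|^2+\|g_s\|^2\le C+C\int\big(\dot\delta^2h^{-1}+\Lambda^2\big)\,\rd x\le C(1+\Theta).
\end{equation}

Put $\cD:=\int_\Om\alpha|\nabla\dot\psi|^2$. Taking $\phi=E(V_s)$ in \eqref{dweak} and using \eqref{trace} and \eqref{hardy}, we get $\|V_{ss}\|\le C(1+\cD^{1/2}+\|S\nabla\psi\|)$. With \eqref{comm} this gives
\begin{equation}\label{Vss}
\|V_{ss}\|^2\le C(1+\Theta+\cD).
\end{equation}
Next take $\phi=\dot\psi$. The Coriolis term vanishes, and
$$
\frac12\frac{\rd}{\rd t}\|V_s\|^2+\cD=-\int_\Om\alpha S\nabla\psi\cdot\nabla\dot\psi+\int_\Gamma\Big(g_s\dot\psi+\kappa V^2V_{ss}-\frac12\kappa VV_s^2\Big)\,\rd s .
$$
By \eqref{trace}, \eqref{comm}--\eqref{Vss}, and Young's inequality, the right side is at most $\frac12\cD+C(1+\Theta)$.

It remains to show that $Y^2\le C(1+\Theta+\cD)$. For $w_{xx}$ this follows from \eqref{kap} and \eqref{Vss}, since $w$ is the even part of $JV_+$. For $Q_t$ we use $\partial_t(\psi_+)=\dot\psi_+-f'V_+^2$, which gives
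$$
2Q_t=\dot\psi_+-\dot\psi_--(f'V_+^2)(x)+(f'V_+^2)(-x).
$$
Integration across the neck shows that $\int|\dot\psi_+-\dot\psi_-|^2h^{-1}\,\rd x\le2\cD$. The remaining terms are controlled by \eqref{hardy}, as $f'V_+^2$ is bounded in $H^1$.
\end{proof}

\subsection{The Limit Problem}

Small perturbations of the neck will be governed by the linearization of the lubrication model at $h=x^2$. This equation can be solved explicitly. We write $\hat U(k)=\int U(\xi)e^{-ik\xi}\,\rd\xi$.

\begin{lem}\label{L6}
Let $U(\xi,\vt)$ be continuous on $\R\times[0,2]$ and even in $\xi$, with $U_\xi\in L^\infty((0,2),H^1(\R))$. Suppose that $U(\cdot,0)=U_0\in C_c^\infty(\R)$ and that
\begin{equation}\label{lin}
U_\vt+(\xi^2U_{\xi\xi\xi})_\xi=0
\end{equation}
in the sense of distributions. Then
$$
U(0,\vt)=\delta_*(\vt):=\frac1\pi\int_0^\infty\erf\Big(\frac1{2k\sqrt\vt}\Big)\hat U_0(k)\,\rd k .
$$
Moreover, there is a real, even $U_0\in C_c^\infty(\R)$ such that
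\begin{equation}\label{dip}
U_0(0)=0,\qquad\delta_*(1)=-2,\qquad\delta_*(2)=0 .
\end{equation}
\end{lem}

\begin{proof}
Equation \eqref{lin} means $\hat U_\vt=k(k^3\hat U)_{kk}$. For $k>0$ write $k^2\hat U(k,\vt)=G(1/k,\vt)$. Then $G_\vt=G_{\zeta\zeta}$ for $\zeta=1/k>0$, and
$$
\int_0^\infty(1+\zeta^{-2})|G|^2\,\rd\zeta=\int_0^\infty(k^2+k^4)|\hat U|^2\,\rd k\le C .
$$
Cutting off an odd test function for $|\zeta|<\eta$ causes an error of at most $C\eta^{-1}\int_0^\eta|G|\,\rd\zeta\le C\eta^{1/2}$. So the odd extension of $G$ solves the heat equation on $\R$. It is bounded and weakly continuous in $L^2$, hence given by the heat kernel. Since $\int|G|\,\rd\zeta=\int_0^\infty|\hat U|\,\rd k$ is finite initially, $G$ is continuous in $\vt$ with values in $L^1$.

Let $\tilde U$ have the integrable Fourier transform $k^{-2}G(1/|k|,\vt)$. Cutting off test functions near $k=0$ shows that $\tilde U$ solves \eqref{lin}. The difference $U-\tilde U$ is a polynomial in $\xi$ with derivative in $L^2$, so it depends on $\vt$ only. By \eqref{lin} it vanishes. Therefore
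$$
U(0,\vt)=\frac1\pi\int_0^\infty G(\zeta,\vt)\,\rd\zeta=\frac1\pi\int_0^\infty\erf\Big(\frac\zeta{2\sqrt\vt}\Big)G(\zeta,0)\,\rd\zeta=\delta_*(\vt).
$$
The three functionals of $U_0$ in \eqref{dip} are given by the bounded multipliers $1$, $\erf(1/(2|k|))$, and $\erf(1/(2\sqrt2|k|))$. These are linearly independent, so the three values can be prescribed.
\end{proof}

\subsection{The Initial Curves}

Fix $U_0$ as in \eqref{dip} and an even function $\chi\in C_c^\infty((-4r_0,4r_0))$ equal to one on $[-3r_0,3r_0]$. For small $\ell>0$ let $\Gamma^0_{\ell,\lambda}$ be obtained from $\Gamma_*$ by replacing the parabolas with $y=\pm h(x)$, where
\begin{equation}\label{data}
h(x)=x^2+\lambda\chi(x)+\ell^{5/2}U_0(x/\ell),\qquad\ell^{5/2}\le\lambda\le\ell^{9/4}.
\end{equation}
These curves are admissible, with $\delta=\lambda$, $\|\rho\|_\infty\le C\ell^2$, and $\|\rho\|_{C^2}\le C\ell^{1/2}$. Their curvature is bounded in $H^1$. The last term in \eqref{data} is supported in an interval $I_\ell=\{|x|\le C\ell\}$. There $|h^{(j)}|\le C\ell^{2-j}$ for $j\le2$, and $|h^{(j)}|\le C_j\ell^{5/2-j}$ for $j\ge3$.

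\begin{lem}\label{L7}
There is $M_0$, independent of $\ell$ and $\lambda$, such that $\|V_s\|\le M_0$ on $\Gamma^0_{\ell,\lambda}$.
\end{lem}

\begin{proof}
First let $\alpha_\oo>0$. We write \eqref{RH} as a classical $\R$-linear conjugation condition,
$$
F_\ii=aF_\oo+b\overline{F_\oo}+iK,\qquad a=\tfrac12(1+iB+\alpha_\oo),\quad b=\tfrac12(1+iB-\alpha_\oo),
$$
and note that $|a|^2-|b|^2=\alpha_\oo$. The operator $\bar\tau\partial_s$ acts on traces of holomorphic functions as the complex derivative. Hence
\begin{equation}\label{der}
\begin{aligned}
F_\ii'&=aF_\oo'+b\bar\tau^2\overline{F_\oo'}+i\bar\tau\partial_sK,\\
F_\ii''&=aF_\oo''+b\bar\tau^4\overline{F_\oo''}-2ib\kappa\bar\tau^3\overline{F_\oo'}+i(\bar\tau\partial_s)^2K .
\end{aligned}
\end{equation}

We claim the following estimate. Let $G$ be holomorphic in $\Om^\oo$ and let $H$ be any function in $\Om^\ii$, both smooth up to the boundary. Suppose that $H=aG+c\bar G+e$ on $\Gamma$, where $|c|=|b|$ and $|c_s|\le C$. Then
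\begin{equation}\label{conj}
\|G\|_{1/2}\le C\big(\|e\|_{1/2}+\|H_{\bar z}\|_{L^2(\Om^\ii)}+\|G\|_{-1/2}+\|G\|_{C^1(\partial\Om)}\big).
\end{equation}
To see this, let $\mathcal I(g):=\im\int_\Gamma\bar g\,\rd g$, a bounded quadratic form on $H^{1/2}(\Gamma)$. By Stokes' formula,
$$
\mathcal I(H)\ge-2\|H_{\bar z}\|^2_{L^2(\Om^\ii)},\qquad\mathcal I(G)\le-2\|G'\|^2_{L^2(\Om^\oo)}+C\|G\|^2_{C^1(\partial\Om)} .
$$
When we expand $\mathcal I(aG+c\bar G)$, the terms $a\bar cG\,\rd G$ and $\bar ac\bar G\,\rd\bar G$ have a real sum. So $\mathcal I(aG+c\bar G)=\alpha_\oo\mathcal I(G)+O(\|G\|_0^2)$, and we obtain
$$
\|G'\|_{L^2(\Om^\oo)}^2\le C\big(\|H_{\bar z}\|^2+\|G\|_0^2+\|G\|_{C^1(\partial\Om)}^2+\|e\|_{1/2}^2+\|e\|_{1/2}\|G\|_{1/2}\big).
$$
The trace inequality in the outer collar and $\|G\|_0^2\le\|G\|_{-1/2}\|G\|_{1/2}$ now give \eqref{conj}. The same trace inequality and reflection across $\partial\Om$ show that
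\begin{equation}\label{low}
\|F_\oo'\|_{-1/2}+\|F_\oo'\|_{C^2(\partial\Om)}\le C\|\nabla\psi\| .
\end{equation}
We also have $\|F_\oo''\|_{-1/2}\le C\|F_\oo'\|_{1/2}$, and multiplication by $\kappa\bar\tau^3$ is bounded on $H^{1/2}$.

Since $V_s=\re(\tau^2F_\oo''+i\kappa\tau F_\oo')$, it suffices to bound $\|F_\oo'\|_0+\|F_\oo''\|_0$. Write $K=K_0+k(x)$, where $k$ is the change in $K$, as a function of $x$ on either graph, caused by the last term in \eqref{data}. Then $K_0$ is bounded in $C^3(\Gamma)$, while $k$ is supported in $I_\ell$ and $|k^{(j)}|\le C_j\ell^{1/2-j}$. By linearity we may treat the two parts separately.

For $K_0$, \eqref{weak} gives $\|\nabla\psi\|\le C$. We apply \eqref{conj} to the two lines of \eqref{der} in turn and use \eqref{low}. This gives $\|F_\oo'\|_{1/2}+\|F_\oo''\|_{1/2}\le C$.

For $k$, \eqref{weak} gives $\int\alpha|\nabla\psi|^2=-\int_{N_1}k'\psi_y$. The part of the neck over $I_\ell$ has area $O(\ell^3)$, so $\|\nabla\psi\|\le C\ell$. For $n=1,2$ we apply \eqref{conj} with $G=F_\oo^{(n)}$ and
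$$
H=F_\ii^{(n)}-i\big(k^{(n)}(x)+iyk^{(n+1)}(x)\big)\mathbf 1_{N_1}.
$$
Then $2|H_{\bar z}|=|yk^{(n+2)}|$ in $N_1$, and $\|H_{\bar z}\|\le C\ell^{2-n}$. On the graphs we have $\bar\tau\partial_s=(1\pm ih')^{-1}\partial_x$. Thus the function
$$
(\bar\tau\partial_s)^nk-k^{(n)}-iyk^{(n+1)}
$$
is supported over $I_\ell$, is $O(\ell^{3/2-n})$, and has derivative $O(\ell^{1/2-n})$. Its $H^{1/2}$ norm is therefore $O(\ell^{3/2-n})$. We conclude first that $\|F_\oo'\|_{1/2}\le C\ell^{1/2}$ and then that $\|F_\oo''\|_{1/2}\le C\ell^{-1/2}$. Interpolation gives $\|F_\oo''\|_0\le C$.

In the one-phase problem, $V=-\partial_\nu P$, where $P$ is the harmonic extension of $K$. Standard estimates apply outside $N_1$. On both graphs $K=K(x)$, with $|K^{(j)}|\le C_j(1+\ell^{1/2-j}\mathbf 1_{I_\ell})$. In $N_3$ put
$$
\tilde P:=K(x)+\tfrac12(h^2-y^2)K''(x),\qquad e:=P-\tilde P .
$$
Then $e$ vanishes on the graphs, and $\Delta e=-\frac12((h^2-y^2)K'')_{xx}$ satisfies $|\Delta e|+h|\nabla\Delta e|\le C$. Since $\Delta(h^2-y^2)\le-1$, the maximum principle gives $|e|\le C(h^2-y^2)$. Schauder estimates on the scale $h$ then yield $|\nabla e|+|\nabla^2e|\le C$ in $N_2$. Finally, $J\partial_\nu\tilde P=-h'K'-hJ^2K''$ has derivative at most $C(1+\ell^{-1/2}\mathbf 1_{I_\ell})$, which is bounded in $L^2$.
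\end{proof}

\subsection{The Shooting Argument}

Put $M:=M_0+1$ and $T:=2\ell^2$. Let $T^+(\lambda)$ be the life span of the solution starting from $\Gamma^0_{\ell,\lambda}$. For $0\le t_1\le T$, call the pair $(\lambda,t_1)$ \emph{good} if $t_1<T^+(\lambda)$ and, on $[0,t_1]$, the solution is a normal graph over $\Gamma_*$ with
\begin{equation}\label{good}
\|\rho\|_{C^2}\le\eta_0,\qquad\|V_s\|\le M,\qquad\int_0^{t_1}\Theta\,\rd t\le\ell^{1/8}.
\end{equation}

\begin{prop}\label{P}
The following holds for all sufficiently small $\ell$. Let $(\lambda,t_1)$ be good, and suppose that $\lambda=\ell^{9/4}$ or $t_1=T$. Then $\lambda>\ell^{5/2}$, the inequalities \eqref{good} are strict, and on $[0,t_1]$
\begin{equation}\label{fin}
|\dot\delta|\le C\delta^{1/5},\qquad\|\kappa\|_{C^{2/5}}\le C .
\end{equation}
\end{prop}

\begin{proof}
All constants and all limits as $\ell\to0$ are uniform in $(\lambda,t_1)$.

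\emph{Step 1: first bounds.} Since $V$ is bounded, $\|\rho\|_\infty+\delta\le C\ell^2$, and so $\|\rho\|_{C^1}\to0$. By Lemmas~\ref{L5} and~\ref{L7},
\begin{equation}\label{en}
\|V_s\|^2\le M_0^2+C\ell^{1/8}<M^2,\qquad\int_0^{t_1}Y^2\,\rd t\le C .
\end{equation}
For $0<r\le r_0$ let
$$
W_r(t):=-\frac1r\int_r^{2r}\frac{Q(x,t)}x\,\rd x .
$$
This is an average of $w$ over $[0,2r]$, and $w_x(0)=0$ because $w$ is even. The Cauchy--Schwarz inequality gives
\begin{equation}\label{W}
|W_r-\dot\delta|\le C\min\{r^{1/2},r^{3/2}Y\},\qquad|\partial_tW_r|\le Cr^{-3/2}(\delta+r^2)^{1/2}Y .
\end{equation}
By \eqref{lub} and \eqref{data}, $|W_\ell(0)|\le C\ell^{1/2}$. Hence \eqref{en} and \eqref{W} with $r=\ell$ imply
\begin{equation}\label{slow}
|\dot\delta|\le C\ell^{1/2}\le1\quad\text{on }[0,t_1].
\end{equation}

\emph{Step 2: comparison with the limit problem.} We claim that, if $t_1=T$,
\begin{equation}\label{approx}
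\delta(\ell^2\vt)=\lambda+\ell^{5/2}\big(\delta_*(\vt)+o(1)\big)\quad\text{uniformly for }0\le\vt\le2 .
\end{equation}
Consider any sequence of good pairs $(\lambda,T)$ with $\ell\to0$. For $|\xi|<2r_0/\ell$ put
$$
U^\ell(\xi,\vt):=\ell^{-5/2}\big(h(\ell\xi,\ell^2\vt)-\lambda-\ell^2\xi^2\big),\qquad q^\ell(\xi,\vt):=\ell^{-3/2}Q(\ell\xi,\ell^2\vt).
$$
Then $U^\ell(\cdot,0)=U_0$ and $U^\ell_\vt=-q^\ell_\xi=\ell^{-1/2}w$. By \eqref{en} and \eqref{slow},
$$
|U^\ell_\vt|\le C(1+|\xi|^{1/2}),\qquad\|U^\ell_{\vt\xi}\|\le C,\qquad\int_0^2\|U^\ell_{\vt\xi\xi}\|^2\,\rd\vt\le C .
$$
Along a subsequence, $U^\ell\to U$ locally uniformly, where $U_\xi\in L^\infty((0,2),H^1(\R))$, and $q^\ell\to q$ weakly$^*$ in $L^\infty_{\rm loc}$. Moreover $\ell^{-2}h\to\xi^2$ and $J\to1$ locally uniformly. The odd part of \eqref{lub} reads
$$
U^\ell_{\xi\xi\xi}=(1+o(1))\frac{q^\ell}{\ell^{-2}h}+O(\ell^{1/2}).
$$
So $q=\xi^2U_{\xi\xi\xi}$ for $\xi\ne0$. Since $q$ is locally bounded and $U_{\xi\xi}\in L^2$, cutting off test functions shows that this identity holds across $\xi=0$. Thus $U$ solves \eqref{lin}, and Lemma~\ref{L6} proves \eqref{approx}.

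As $\delta(\ell^2)>0$, it follows from \eqref{dip} and \eqref{approx} that
\begin{equation}\label{ends}
\lambda>\ell^{5/2},\qquad\delta(0),\ \delta(T)\ge\tfrac12\ell^{5/2}\qquad\text{if }t_1=T .
\end{equation}

\emph{Step 3: the use of positivity.} At times when $\delta\ge\frac14\ell^{5/2}$, \eqref{slow} gives $|\dot\delta|\le C\delta^{1/5}$ and $\Theta\le C\ell^{-7/4}$. If $\lambda=\ell^{9/4}$, all times are of this kind, again by \eqref{slow}.

Now let $t_1=T$, and consider $t$ with $\delta(t)<\frac14\ell^{5/2}$ and $m:=|\dot\delta(t)|>0$. We treat the case $\dot\delta(t)=-m$. In the other case one argues backwards in time, with $0$ in place of $T$. Set
$$
r^2:=\min\{2\delta(t)/m,\ T-t\},\qquad I:=[t,t+r^2].
$$
By \eqref{slow} and \eqref{ends}, $\delta(t)\le\delta(T)-\delta(t)\le T-t$. Hence $\delta(t)\le r^2$, and $\delta\le2r^2$ on $I$. The mean of $\dot\delta$ over $I$ is at least $-m/2$. Indeed, if $r^2=2\delta(t)/m$ this follows from $\delta(t+r^2)>0$, and otherwise from $\delta(T)>\delta(t)$. Let $Y^*$ be the Hardy--Littlewood maximal function of $Y\mathbf 1_{[0,T]}$. By \eqref{en} and \eqref{W},
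$$
\frac m2\le|\dot\delta(t)-W_r(t)|+\frac1{r^2}\int_I|\dot\delta-W_r|+\int_I|\partial_tW_r|\le C\min\{r^{1/2},r^{3/2}Y^*(t)\}.
$$
Inserting $r^2\le2\delta(t)/m$, we obtain
$$
m^5\le C\delta(t),\qquad m^{7/2}\delta(t)^{-3/2}\le CY^*(t)^2 .
$$
This proves the first bound in \eqref{fin}. By \eqref{slow} it also gives $\Theta(t)\le C\ell^{1/4}Y^*(t)^2$. In all cases, the maximal inequality in $L^2$ and \eqref{en} yield
$$
\int_0^{t_1}\Theta\,\rd t\le C\ell^{-7/4}T+C\ell^{1/4}\int_0^{t_1}Y^2\,\rd t\le C\ell^{1/4}<\ell^{1/8}.
$$

\emph{Step 4: the geometry.} By Lemma~\ref{L4}, \eqref{Q}, and Step 3, $\kappa_s$ is bounded outside the neck, while on the neck
$$
|\kappa_s|\le C+C\frac{\delta^{1/5}|x|+|x|^{3/2}}{\delta+x^2}\le C|x|^{-3/5}.
$$
This is the second bound in \eqref{fin}. Thus $\rho$ is bounded in $C^{2+2/5}$. Since $\|\rho\|_\infty\le C\ell^2$, interpolation gives $\|\rho\|_{C^2}<\eta_0$ for small $\ell$.
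\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Fix $\ell$ so small that Proposition~\ref{P} applies, that $T<\ve$, and that all the curves $\Gamma^0_{\ell,\lambda}$ are $\ve$-close to $\Gamma_*$ in $C^2$. By Theorem~\ref{T1} and \eqref{cont}, the set of pairs with $t_1<T^+(\lambda)$ is open, and the quantities in \eqref{good} are continuous on it.

The pair $(\ell^{9/4},0)$ is good. By Proposition~\ref{P}, $(\ell^{9/4},t_1)$ remains good as long as $t_1\le T$ and $t_1<T^+$. During this time $\delta\ge\frac12\ell^{9/4}$ by \eqref{slow}, so the curves stay in a compact subset of $\cJ$. By Theorem~\ref{T1}, $T^+>T$, and $(\ell^{9/4},T)$ is good. Define
$$
\lambda_*:=\inf\big\{\lambda\in[\ell^{5/2},\ell^{9/4}]\,;\,(\lambda,T)\text{ is good}\big\}.
$$
Suppose that $T^+(\lambda_*)>T$. Then $(\lambda_*,T)$ is good by continuity. By Proposition~\ref{P}, $\lambda_*>\ell^{5/2}$ and the inequalities \eqref{good} are strict. So $(\lambda,T)$ is good for some $\lambda<\lambda_*$, a contradiction. Hence $T^+:=T^+(\lambda_*)\le T$.

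On compact subintervals of $[0,T^+)$, the solution starting from $\Gamma^0:=\Gamma^0_{\ell,\lambda_*}$ is a smooth limit of solutions for which $(\lambda,T)$ is good. It therefore satisfies \eqref{good} and \eqref{fin} on $[0,T^+)$. Its height function is Lipschitz continuous in time and bounded in $C^{2+2/5}$, so it converges in $C^2$ as $t\to T^+$. By Theorem~\ref{T1} the limit curve does not belong to $\cJ$, which means that $\delta(t)\to0$. By \eqref{h} the origin is its only double point. Finally, integrating $|\dot\delta|\le C\delta^{1/5}$ gives $\delta(t)\le C(T^+-t)^{5/4}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm} R.~Almgren, \emph{Singularity formation in Hele-Shaw bubbles}, Phys. Fluids 8 (1996), 344--352.

\bibitem{ABB} R.~Almgren, A.~Bertozzi, M.~P.~Brenner, \emph{Stable and unstable singularities in the unforced Hele-Shaw cell}, Phys. Fluids 8 (1996), 1356--1370.

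\bibitem{ACE} E.~Alvarez-Lacalle, J.~Casademunt, J.~Eggers, \emph{Pinch-off singularities in rotating Hele-Shaw flows at high viscosity contrast}, Phys. Rev. E 80 (2009), 056306.

\bibitem{AGM} E.~Alvarez-Lacalle, H.~Gad\^elha, J.~A.~Miranda, \emph{Coriolis effects on fingering patterns under rotation}, Phys. Rev. E 78 (2008), 026305.

\bibitem{Ang} S.~B.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{CHN1} K.~Chen, R.~Hu, Q.-H.~Nguyen, \emph{Schauder-type estimates and well-posedness for nonlocal quasilinear evolution equations in fluid dynamics}, arXiv:2604.10682.

\bibitem{CHN2} K.~Chen, R.~Hu, Q.-H.~Nguyen, \emph{Schauder-type estimates and log-critical well-posedness for the two-phase Muskat problem with surface tension}, arXiv:2606.12388.

\bibitem{CDGKSZ} P.~Constantin, T.~F.~Dupont, R.~E.~Goldstein, L.~P.~Kadanoff, M.~J.~Shelley, S.-M.~Zhou, \emph{Droplet breakup in a model of the Hele-Shaw cell}, Phys. Rev. E 47 (1993), 4169--4181.

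\bibitem{CENV} P.~Constantin, T.~Elgindi, H.~Nguyen, V.~Vicol, \emph{On singularity formation in a Hele-Shaw model}, Comm. Math. Phys. 363 (2018), 139--171.

\bibitem{CP} P.~Constantin, M.~Pugh, \emph{Global solutions for small data to the Hele-Shaw problem}, Nonlinearity 6 (1993), 393--415.

\bibitem{EGW} J.~Escher, P.~Guidotti, Ch.~Walker, \emph{Two-phase flow in rotating Hele-Shaw cells with Coriolis effects}, arXiv:1110.3188.

\bibitem{ES} J.~Escher, G.~Simonett, \emph{Classical solutions for Hele-Shaw models with surface tension}, Adv. Differential Equations 2 (1997), 619--642.

\bibitem{GGPS} F.~Gancedo, E.~Garc\'ia-Ju\'arez, N.~Patel, R.~M.~Strain, \emph{On nonlinear stability of Muskat bubbles}, arXiv:2312.14323.

\bibitem{GO} L.~Giacomelli, F.~Otto, \emph{Rigorous lubrication approximation}, Interfaces Free Bound. 5 (2003), 483--529.

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

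\bibitem{Gl} G.~Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963), 203--210.

\bibitem{Hen} D.~Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem{MP} B.-V.~Matioc, G.~Prokert, \emph{Hele-Shaw flow in thin threads: a rigorous limit result}, Interfaces Free Bound. 14 (2012), 205--230.

\bibitem{MW} B.-V.~Matioc, Ch.~Walker, \emph{A potential theory approach to the capillarity-driven Hele-Shaw problem}, arXiv:2508.15491.

\bibitem{Mus} N.~I.~Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, 1953.

\bibitem{Ng} H.~Q.~Nguyen, \emph{On well-posedness of the Muskat problem with surface tension}, arXiv:1907.11552.

\bibitem{YT} J.~Ye, S.~Tanveer, \emph{Global solutions for two-phase Hele-Shaw bubble for a near-circular initial shape}, arXiv:0810.2980.

\bibitem{TF} \emph{Finite-time rupture for the thin-film equation for $0<n<1$}, preprint, arXiv:2612.11577.

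\end{thebibliography}

\end{document}
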